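\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\n}[2]{\| #1 \|_{#2}}
\newcommand{\eop}{\hfill $\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{satz}{Theorem}

\begin{document}

\title{A long-time bilinear estimate with application to global wellposedness of gKdV-3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Cauchy problem
\[u_t+u_{xxx}+(u^4)_x=0,\hspace{1cm}u(0)=u_0\in H^s(\R),\]
is globally wellposed for real valued data of any size in the whole subcritical range $s>-\frac16$. Previously this was known for $s>-\frac1{24}$. For every $s>-\frac16$ the $H^s$-norm grows at most like $\exp(C\sqrt{\log |t|})$. Both results follow from an a priori bound at the critical regularity: data of size $\delta\ll1$ in the inhomogeneous space $H^{-1/6}(\R)$ stay of size $\delta$ for a time $\exp(\gamma\log^2\delta)$. The proof rests on a bilinear estimate for the product of an Airy wave with the low frequency part of the nonlinear solution.
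\end{abstract}

\vspace{0.5cm}

This note is concerned with the global existence of real valued solutions of
\[u_t+u_{xxx}+(u^4)_x=0,\hspace{1cm}u(0)=u_0\in H^s(\R),\]
the generalized Korteweg-de Vries equation of order three (gKdV-3). Gr\"unrock \cite{G} proved local wellposedness for all $s$ above the scaling exponent $-\frac16$, and global wellposedness for $s\ge0$. Tao \cite{T} reached the critical space $\dot H^{-1/6}$, locally for large and globally for small data; see also Koch and Marzuola \cite{KM}. For large data below $L^2$, the $I$-method gave global wellposedness for $s>-\frac1{42}$ (Gr\"unrock, Panthee and Silva \cite{GPS}) and then for $s>-\frac1{24}$ (Correia \cite{C}), with a polynomial bound on the norm. We close the remaining gap to the local theory of \cite{G}: the problem is globally wellposed for \emph{every} $s>-\frac16$, and
\[\n{u(t)}{H^s}\le C(s,\n{u_0}{H^s})\exp\Big(A_s\sqrt{\log(2+|t|)}\Big).\]
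This is Theorem \ref{t2}. At the endpoint $s=-\frac16$ we obtain global solutions under an additional condition which is weaker than any positive amount of extra regularity (Corollary \ref{k2}). The case of arbitrary data in $H^{-1/6}$ is not settled here.

By scaling and the local theory, it will suffice to prove that smooth real solutions satisfy, for $s\ge-\frac16$,
\begin{equation}\label{main}
\n{u(t)}{H^s}\le C_s\n{u_0}{H^s}\quad\mbox{for }|t|\le\exp(\gamma\log^2\delta),\quad\mbox{if }0<\delta:=\n{u_0}{H^{-1/6}}\le\delta_s .
\end{equation}
Wide solitons are small in $H^{-1/6}$, so the low frequencies of $u$ need not disperse. However, their mass moves slowly and is crossed only once by a high frequency wave. This yields a bilinear estimate on long time intervals, whose length we can increase by a factor $\delta^{-c}$ from one dyadic frequency to the next.

Bilinear estimates from interaction identities go back to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} and to Planchon and Vega \cite{PV}. Ifrim and Tataru \cite{IT} bootstrap them in frequency localized form. Dodson \cite{D} combined long-time Strichartz estimates, proved by induction on the frequency, with the $I$-method. Closest in method is the recent work of Su and Zhao \cite{SZ} on the defocusing cubic Schr\"odinger equation on $\R^3$, where a high-low interaction identity and an induction on the frequency give the full subcritical range. Frequency dependent time intervals, which there shrink as the frequency grows, are used in \cite{KT} and \cite{IKT}.

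\medskip

We fix some notation. The letters $H,K,L,M,N$ denote dyadic numbers $\ge1$, and constants in $\lesssim$ are absolute unless indicated otherwise. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. Let $\chi$ be smooth, even and nonincreasing in $|\xi|$, with $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. For $h>0$ let $P_{\le h}$ have the symbol $\chi(\xi/h)$. We put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, $u_N=P_Nu$, $u_{\le N}=P_{\le N}u$ and $\Omega_N=\{N/2\le|\xi|\le2N\}$. A function of $(t,x)$ is called \emph{smooth} if it is $C^1$ in time with values in every $H^k$. Real data in $\bigcap_kH^k$ have global smooth solutions, see Corollary 2.7 in \cite{KPV93}.

Space-time norms and integrals are taken over $J\times\R$, where $J$ is a compact interval, and $\ell_N=\log(2+|J|N^3)$. Let $S(t)=e^{-t\partial_x^3}$. For right continuous $f:J\to L^2$ we use the quadratic variation norm (see \cite{KT}, \cite{HHK})
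\[\n{f}{V}=\sup_{t\in J}\n{f(t)}{L^2}+\sup_{t_0<\dots<t_n}\Big(\sum_{j=1}^n\n{S(-t_j)f(t_j)-S(-t_{j-1})f(t_{j-1})}{L^2}^2\Big)^{\frac12}.\]
An \emph{$N$-wave} is a function $\phi=S(t)\phi_0$ with $\n{\phi_0}{L^2}\le1$ and spectrum in $\Omega_N$. For $f$ with spectrum in $[-2K,2K]$ we define
\[\beta_N(f)=\sup_{\phi\ N\mbox{\scriptsize-wave}}\n{f\phi}{L^2_{xt}},\qquad\n{f}{W_K}=\sup_{t\in J}\n{f(t)}{L^2}+\sup_{N\ge C_0K}N\beta_N(f),\]
with the constant $C_0$ of Lemma \ref{l1}. We write $V(J)$ and $W_K(J)$ if the interval matters. Both norms are invariant under translations in $x$, increase with $J$, and are subadditive when $J$ is cut into adjacent compact intervals.

Our basic tool is the following bilinear estimate. Its constants do not depend on $J$, although no dispersive bound on $v$ is assumed.

\begin{lemma}\label{l1}
There is an absolute dyadic constant $C_0\ge8$ with the following property. Let $v$ be a smooth real solution of $v_t+v_{xxx}+(v^4)_x=G_x$ with spectrum in $[-2H,2H]$ and $m:=\n{v}{L^\infty_tL^2_x}\le H^{1/6}$. Then for $N\ge C_0H$
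\[N^2\beta_N(v)^2\lesssim m^2+\sup_\phi\Big|\iint a_\phi\,v\,G_x\Big|,\qquad a_\phi(t,x)=\int_{-\infty}^x|\phi(t,y)|^2dy,\]
where the supremum is taken over all $N$-waves.
\end{lemma}

Proof: Put $\beta=\beta_N(v)$, which is finite since $v$ is bounded. For $a=a_\phi$ we have $0\le a\le1$ and
\[a_t=3|\phi_x|^2-(|\phi|^2)_{xx},\qquad(v^2)_t=-(v^2)_{xxx}+\big(3v_x^2-\tfrac85v^5\big)_x+2vG_x.\]
We integrate by parts and use $a_x=|\phi|^2$. The two terms containing $(|\phi|^2)_{xx}v^2$ cancel, and
\[\frac{d}{dt}\int av^2dx=\int\Big(3v^2|\phi_x|^2-3v_x^2|\phi|^2+\tfrac85v^5|\phi|^2+2avG_x\Big)dx.\]
Now $v_x$ is the convolution of $v$ with a kernel of $L^1$-norm $O(H)$, and $\beta_N$ is translation invariant. Hence $\n{v_x\phi}{L^2_{xt}}\lesssim H\beta$. By Bernstein's inequality $\n{v}{L^\infty_{xt}}^3\lesssim H^{3/2}m^3\le H^2$. Integration over $J$ therefore gives
\[\n{v\phi_x}{L^2_{xt}}^2\lesssim m^2+H^2\beta^2+\Big|\iint avG_x\Big|.\]
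Every $N$-wave is of the form $\frac2N\phi_x$ with an $N$-wave $\phi$. So the supremum of the left hand side is at least $N^2\beta^2/4$, and the term $H^2\beta^2$ is absorbed if $C_0$ is large.
\eop

Next we collect the known facts about $V$ that we need. A \emph{step wave} is a finite sum $g=\sum_j1_{[t_{j-1},t_j)}(t)S(t)g_j$ with $t_0<t_1<\dots$ in $J$. We write $[g]_p$ for the $\ell^p$-norm of the sequence $(\n{g_j}{L^2})_j$. Clearly $\n{g}{V}\lesssim[g]_2$.

\begin{lemma}\label{l2}
\begin{itemize}
\item[i)] Every $f\in V$ is the sum in $L^\infty_tL^2_x$ of step waves $f^k$, $k\ge0$, whose spectra lie in that of $f$, with $[f^k]_p\lesssim2^{-k(1-2/p)}\n{f}{V}$ for $2\le p\le\infty$.
\item[ii)] We have $\n{f}{L^8_{xt}}\lesssim\n{f}{V}$. If $f$ has spectrum in $\Omega_N$, then also
\[\n{f}{L^6_{xt}}\lesssim N^{-\frac16}\n{f}{V},\qquad\n{f}{L^4_tL^\infty_x}\lesssim N^{-\frac14}\n{f}{V}.\]
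For step waves $\n{f}{V}$ may be replaced by $[f]_8$, $[f]_6$ and $[f]_4$, respectively.
\item[iii)] Let $f,g$ have spectra in $[-2N,2N]$, and let $\big||\xi|-|\eta|\big|\ge h$ for $\xi$ in the first and $\eta$ in the second. For step waves $\n{fg}{L^2_{xt}}\lesssim h^{-1}[f]_2[g]_2$. For general $f,g$ and $h\ge10^{-3}N$,
\[\n{fg}{L^2_{xt}}\lesssim\ell_N^2N^{-1}\n{f}{V}\n{g}{V}.\]
\item[iv)] If $f$ has spectrum in $[-2K,2K]$ and $g$ in $\Omega_N$, $N\ge C_0K$, then
\[\n{fg}{L^2_{xt}}\lesssim\ell_N^2N^{-1}\min(\n{f}{V},\n{f}{W_K})\n{g}{V}.\]
\item[v)] If $f$ is smooth and $t_0\in J$, then
\[\n{f}{V}\le\n{f(t_0)}{L^2}+2\sup_{[g]_2\le1}\Big|\iint(f_t+f_{xxx})\bar g\Big|.\]
\end{itemize}
\end{lemma}

Quotation/proof: The arguments are those of \cite{HHK}, Section 2. For i) let $\n{f}{V}=1$. Approximate $S(-t)f(t)$ within $2^{-k}$ by a step function, starting a new step at the infimum of the times at which the error would exceed $2^{-k}$. There are at most $4^k+1$ steps. The difference of two consecutive approximations has $O(4^k)$ steps of size $O(2^{-k})$, and i) follows.

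For free solutions ii) is contained in Theorem 2.1 of \cite{KPV91}, combined with Sobolev's embedding for $L^8$; see also Lemma 2 in \cite{G}. Summing over the steps gives the claim for step waves, and i) gives it in general.

Lemma 1 of \cite{G} states that the bilinear operator with symbol $|\xi^2-\eta^2|^{1/2}$ maps two free solutions with $L^2$ data boundedly to $L^2_{xt}$. Replacing the Fourier transforms of the data by their moduli, we get iii) for free solutions. Summing squares over the steps, we get it for step waves. For $\n{f}{V}=\n{g}{V}=1$, this and Bernstein's inequality yield
\[\n{f^kg^l}{L^2_{xt}}\lesssim N^{-1}\min\big(1,(|J|N^3)^{\frac12}2^{-k-l}\big),\]
and we sum over $k$ and $l$. The bound with $\n{f}{V}$ in iv) is a special case of iii). For the other one use $\n{fg^l}{L^2_{xt}}\le\beta_N(f)[g^l]_2$ and sum over $l$ in the same way. Finally, v) follows from Duhamel's formula and the self-duality of $\ell^2(L^2)$.
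\eop

From now on let $C_1=32C_0$ and $c_0=10^{-3}$. Given $K$, a \emph{piece of frequency} $N>K$ is a function $f$ with spectrum in $\Omega_N$, and a piece of frequency $K$ is a function with spectrum in $[-2K,2K]$. Their sizes are measured by
\[\n{f}{*}=N^{-\frac16}\n{f}{V}\qquad\mbox{and}\qquad\n{f}{*}=K^{-\frac16}\min(\n{f}{V},\n{f}{W_K}),\]
respectively. For $a=1$ and pieces in $V$, the next lemma is a version of the critical estimates in \cite{T} and \cite{KM}. What matters here is that the pieces of frequency $K$ are only required to lie in $W_K$, and that a weight is allowed.

\begin{lemma}\label{l3}
Let $f_1,\dots,f_5$ be pieces of frequencies $K\le N_1\le\dots\le N_5$, and let $a\in L^\infty_{xt}$ have spectrum in $[-c_0N_5,c_0N_5]$. Then
\[\Big|\iint a\prod_{i=1}^5f_i\Big|\lesssim\Lambda\,N_5^{-\frac23}\Big(\frac{N_1}{N_5}\Big)^{\frac17}\n{a}{L^\infty_{xt}}\prod_{i=1}^5\n{f_i}{*},\]
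where
\begin{itemize}
\item[i)] $\Lambda=\ell_{N_1}^4$, if $N_5\ge C_1K$,
\item[ii)] $\Lambda=\ell_K^4$, if $N_5\ge C_1K$ and $a=1$,
\item[iii)] $\Lambda=|J|K^3$, if $N_5<C_1K$.
\end{itemize}
\end{lemma}

Proof: Part iii) follows from H\"older's and Bernstein's inequalities. So let $N_5\ge C_1K$, $\n{a}{L^\infty}=1$ and $\n{f_i}{*}=N_i^{-1/6}$. Denote the integral by $I$ and put
\[R=N_5/N_1,\qquad D=N_5^{-1}(N_2N_3N_4)^{-\frac16}\ge N_5^{-\frac32}.\]
We have $D\prod_iN_i^{1/6}=N_5^{-2/3}R^{-1/6}$ and $\ell_{N_5}\lesssim\ell_{N_1}\log(2R)$. Thus it is enough to show
\begin{eqnarray}
|I|&\lesssim&\ell_{N_5}^4D,\label{q1}\\
|I|&\lesssim&\log^5(2R)\,D,\qquad\mbox{if }a=1\mbox{ and }N_1>K.\label{q2}
\end{eqnarray}
If $I\ne0$, then $N_5/2\le8N_4+c_0N_5$, so we may assume $N_4\ge N_5/32\ge C_0K$. For (\ref{q1}) we distinguish three cases.

\emph{Case A: $N_1=N_2=K$.} By Lemma \ref{l2}, iv) and Bernstein's inequality
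\[|I|\le\n{f_1f_4}{L^2_{xt}}\n{f_2f_5}{L^2_{xt}}\n{f_3}{L^\infty_{xt}}\lesssim\ell_{N_5}^4N_5^{-2}N_3^{\frac12}\le\ell_{N_5}^4D.\]

\emph{Case B: $N_2>K$ and $N_1\le N_5/8$.} By Lemma \ref{l2}, ii)--iv)
\[|I|\le\n{f_1f_5}{L^2_{xt}}\prod_{i=2}^4\n{f_i}{L^6_{xt}}\lesssim\ell_{N_5}^2D.\]

\emph{Case C: $N_1\ge N_5/4$.} Here all $N_i>K$. Sharp frequency projections do not increase the $V$-norm. After splitting $I$ into boundedly many terms we may therefore assume that $f_i$ has spectrum in an interval of length $h=c_0N_5$ with centre $\zeta_i$, where $|\zeta_i|\ge124h$ and $|\sum\zeta_i|\le4h$. A sum of five signs is odd. So, if all $|\zeta_i|$ were within $2h$ of $|\zeta_1|$, we would get $|\sum\zeta_i|\ge|\zeta_1|-8h>4h$. Hence Lemma \ref{l2}, iii) applies to some pair of factors. We put the other three in $L^6_{xt}$ and obtain (\ref{q1}).

For (\ref{q2}) we cut the spectra into intervals of length $h=c_0N_1$. There are $O(R^5)$ quintuples of intervals. Their centres satisfy $|\zeta_i|\ge499h$, and we discard the quintuples with $|\sum\zeta_i|>\frac52h$, which do not contribute. Call a remaining quintuple \emph{exceptional} if for some $i$ the four numbers $|\zeta_j|$, $j\ne i$, differ pairwise by at most $2h$. If $r$ is one of these four numbers, then $|\zeta_i+nr|\le\frac{17}2h$ for some $n\in\{0,\pm2,\pm4\}$, and $n=0$ is impossible. So the frequencies in an exceptional quintuple satisfy
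\[0.99r\le|\xi_j|\le1.01r\quad(j\ne i),\qquad1.98r\le|\xi_i|\le4.02r.\]
This implies $R\le16$, $r\sim N_5$ and $|\sum_{j=1}^5\xi_j^3|\ge3r^3$. For $R\le16$ there are boundedly many quintuples, which can be treated one at a time. This leaves two situations.

Suppose first that there is a single quintuple and that it is exceptional. Extend $f_j$ by zero to $t\in\R$ and put $F_j(t)=S(-t)f_j(t)$. Then
\[\n{F_j(\cdot+\tau)-F_j}{L^2(\R^2)}^2=\int_0^{|\tau|}\sum_{n\in\mathbf{Z}}\n{F_j(t+(n+1)\tau)-F_j(t+n\tau)}{L^2}^2\,dt\lesssim|\tau|.\]
Let $\tilde f_j=S(t)(\psi*_tF_j)$, where convolution with $\psi$ is the multiplier $\chi(4\tau/r^3)$ in time. By Minkowski's inequality and Lemma \ref{l2}, ii) we have $\n{f_j-\tilde f_j}{L^2(\R^2)}\lesssim r^{-3/2}$ and $\n{\tilde f_j}{L^8(\R^2)}\lesssim1$. The space-time Fourier transform of $\tilde f_j$ is supported in $|\tau-\xi^3|\le r^3/2$, so $\int_{\R^2}\prod\tilde f_j=0$. Replacing the factors one by one and using H\"older's inequality with exponents $2,8,8,8,8$, we get $|I|\lesssim r^{-3/2}\lesssim D$.

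Suppose now that there is no exceptional quintuple. Decompose the $f_j$ according to Lemma \ref{l2}, i), and consider $\iint\prod f_j^{k_j}$ with $k=k_i=\max_jk_j$. Cases B and C bound this integral by $O(D)$, since no logarithm is lost for step waves. On the other hand, in each quintuple two of the indices $j\ne i$ have values $|\zeta_j|$ more than $2h$ apart. We apply Lemma \ref{l2}, iii) to these two factors and put the other three, including the $i$-th, in $L^6_{xt}$. Summing over the quintuples gives the second bound $O(R^5N_1^{-3/2}2^{-2k/3})$. Altogether
\[|I|\lesssim D\sum_{k\ge0}(k+1)^4\min(1,R^72^{-2k/3})\lesssim\log^5(2R)\,D.\]
\eop

Given $K$ and $J$, a smooth function $u$ is the sum of the pieces $w_K=u_{\le K}$ and $w_M=u_M$, $M>K$. We write
\[\nu_M(u)=\n{w_M}{*},\qquad\rho(u)=\sup_{M\ge K}\nu_M(u).\]

\begin{kor}\label{k1}
Assume either $N\ge C_1K$ and $\Lambda=\ell_K^4$, or $K=1$ and $\Lambda=1+|J|$. If $f$ and $u^{(1)},\dots,u^{(4)}$ are smooth, $f_t+f_{xxx}=\pm P_N\partial_x\prod_iu^{(i)}$ and $t_0\in J$, then
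\[\n{f}{V}\lesssim\n{f(t_0)}{L^2}+\Lambda N^{\frac16}\sum_{i=1}^4\prod_{j\ne i}\rho(u^{(j)})\sum_{M\ge\max(K,N/16)}\Big(\frac NM\Big)^{\frac23}\nu_M(u^{(i)}).\]
\end{kor}

Proof: We use Lemma \ref{l2}, v). If $[g]_2\le1$, then $P_N\partial_x\bar g$ is a piece of frequency $N$ with $\n{P_N\partial_x\bar g}{*}\lesssim N^{5/6}$. Split the $u^{(i)}$ into pieces and order their frequencies as $M_1\le M_2\le M_3\le M$. Only $M\ge N/16$ contributes. Now apply Lemma \ref{l3}, ii) or iii), and observe that $\sum_{M_1\le M_2\le M_3\le M}(M_1/M)^{1/7}\lesssim1$ for fixed $M$.
\eop

The corresponding estimate for the low frequencies comes from Lemma \ref{l1}. It includes the almost conservation of their mass.

\begin{lemma}\label{l4}
Given $H$, let $K=\max(1,H/(4C_1))$. Put $\Lambda=\ell_H^4$ if $K>1$, and $\Lambda=1+|J|$ if $K=1$. If $u$ is a smooth real solution of gKdV-3 with $\rho=\rho(u)\le\frac1{10}$, then for $t_0\in J$
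\[\n{u_{\le H}}{W_H}\lesssim\n{u_{\le H}(t_0)}{L^2}+\Lambda H^{\frac16}\rho^{\frac52}.\]
\end{lemma}

Proof: The function $v=u_{\le H}=\sum_{K\le M_0\le H}w_{M_0}$ satisfies $m=\n{v}{L^\infty_tL^2_x}\le10H^{1/6}\rho\le H^{1/6}$. It solves the equation of Lemma \ref{l1} with
\[G=v^4-P_{\le H}(u^4)=\sum_MG_M,\qquad G_M=\big(1_{\{M\le H\}}-P_{\le H}\big)\sum_{\max M_i=M}\ \prod_{i=1}^4w_{M_i}.\]
The products have spectrum in $[-8M,8M]$, so $G_M=0$ unless $M\ge H/4$. In particular $M\ge C_1K$ if $K>1$. Moreover $v\,\partial_xG_M$ has spectrum in $[-10H,10H]$. On the products, $\partial_x(1_{\{M\le H\}}-P_{\le H})$ acts as convolution with a kernel of $L^1$-norm $O(H)$. We apply Lemma \ref{l3}, i) or iii) to $w_{M_0}$ and translates of the $w_{M_i}$, noting that $N_1\le H$ and $M\le N_5\le4M$. Summing over the lower frequencies as before, we find
\begin{equation}\label{flux}
\Big|\iint b\,v\,\partial_xG_M\Big|\lesssim\Lambda HM^{-\frac23}\rho^5\n{b}{L^\infty_{xt}},\quad\mbox{if $b$ has spectrum in }[-c_0M,c_0M].
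\end{equation}
Since $\frac d{dt}\int v^2=2\int vG_x$, the choice $b=1$ on subintervals of $J$ gives
\begin{equation}\label{mass}
m^2\lesssim\n{v(t_0)}{L^2}^2+\Lambda H^{\frac13}\rho^5.
\end{equation}

Now let $N\ge C_0H$, $\beta=\beta_N(v)$ and $a=a_\phi$ for an $N$-wave $\phi$. We have to estimate $\iint av\,\partial_xG_M$. If $M\ge32H/c_0$, we may replace $a$ by $b=P_{\le16H}a$ without changing the integral, and (\ref{flux}) applies.

There remain boundedly many $M\sim H$. For these we put $h=c_0H/8$ and $b=P_{\le h}a$, so that $b$ is again covered by (\ref{flux}). If $\check\chi$ is the kernel of $P_{\le1}$, then
\[a-b=k(h\,\cdot)*|\phi|^2,\qquad k(x)=1_{\{x>0\}}-\int_{-\infty}^x\check\chi(y)\,dy.\]
The function $k$ is bounded and integrable. Hence $|a-b|^2\lesssim|k(h\,\cdot)|*|\phi|^2$. Translates of $N$-waves are $N$-waves, so
\[\n{(a-b)v}{L^2_{xt}}\lesssim H^{-\frac12}\beta.\]
Each of the boundedly many products in $G_M$ satisfies $\n{\prod w_{M_i}}{L^2_{xt}}\lesssim\Lambda H^{2/3}\rho^4$. Indeed, if all $M_i>K$, we use the $L^8$-estimate. If some $M_i=K$ and $M\ge C_0K$, we use Lemma \ref{l2}, iv) for $w_Kw_M$ and Bernstein's inequality for the other two factors. If $M<C_0K$, then $K=1$, and H\"older's and Bernstein's inequalities suffice. Thus $\n{\partial_xG_M}{L^2_{xt}}\lesssim\Lambda H^{5/3}\rho^4$, and Lemma \ref{l1} yields
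\[N^2\beta^2\lesssim m^2+\Lambda H^{\frac13}\rho^5+H\beta\cdot\Lambda H^{\frac16}\rho^4.\]
Since $H\le N$ and $\Lambda\gtrsim1$, the claim follows from this and (\ref{mass}).
\eop

We can now prove the a priori estimate.

\begin{satz}\label{t1}
There is an absolute constant $\gamma>0$, and for every $s\ge-\frac16$ there are $\delta_s\in(0,1)$ and $C_s$, such that (\ref{main}) holds for all smooth real solutions of gKdV-3.
\end{satz}

Proof: By the symmetry $(t,x)\mapsto(-t,-x)$ we only consider $t\ge0$. Call the given solution $U$ and choose $L$ with $\frac12\delta^{-3}<L\le\delta^{-3}$. Then $u(t,x)=L^{2/3}U(L^3t,Lx)$ is again a solution, and
\begin{equation}\label{equiv}
L^{\frac13}\n{U(L^3t)}{H^s}^2\sim_s\n{u_{\le L}(t)}{L^2}^2+\sum_{N>L}(N/L)^{2s}\n{u_N(t)}{L^2}^2.
\end{equation}
We define
\[\mu_N=\delta\max(N,L)^{\frac16},\qquad e_N=N^{-\frac16}\mu_N.\]
The sequence $e_N$ is nonincreasing, and $e_N\le\delta^{1/2}$. By (\ref{equiv}) with $s=-\frac16$,
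\begin{equation}\label{data}
\n{u_{\le L}(0)}{L^2}\lesssim\mu_L,\qquad\n{u_N(0)}{L^2}\lesssim\mu_N\quad\mbox{for all }N.
\end{equation}
The time scales are
\[T_N=\kappa^{\log_2\min(N,L)},\qquad\mbox{where}\quad\kappa=\lfloor\theta^{1/\log_2(4C_1)}\rfloor,\quad\theta=\delta^{-\frac1{100}}.\]
For small $\delta$ we have $T_L\ge\exp(\gamma\log^2\delta)$ with an absolute $\gamma>0$, and $\log T_L\lesssim\log^2\delta$. For $0\le T\le T_L$ let $X(T)$ be the least number such that, for all compact intervals $J\subset[0,T]$ (points included),
\[\begin{array}{ll}
\n{u_N}{V(J)}\le X(T)\mu_N,&\mbox{whenever }N\ge2,\ |J|\le T_N,\\[1mm]
\n{u_{\le H}}{W_H(J)}\le X(T)\mu_H,&\mbox{whenever }H\le L,\ |J|\le T_H.
\end{array}\]
We claim that, with an absolute constant $C_2$ and for small $\delta$,
\begin{equation}\label{boot}
X(T)\le\theta\quad\Longrightarrow\quad X(T)\le C_2.
\end{equation}

Assume $X(T)\le\theta$. Let $H\le L$ and $J\subset[0,T]$ with $|J|\le T_H$, and take $K$, $\Lambda$, $\rho$ as in Lemma \ref{l4}. The integer $T_H/T_K$ is at most $\theta$. So $J$ can be cut into at most $\theta$ intervals of length at most $T_K$, and $T_K\le T_M$ for all $M\ge K$. By subadditivity
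\[\rho\le\theta X(T)e_K\lesssim\theta^2e_H\le\theta^2\delta^{\frac12}.\]
Furthermore $\Lambda\lesssim\theta$, because $|J|\le\theta$ if $K=1$, and $\ell_H\lesssim\log^2\delta$ in any case. Hence $\Lambda\rho^{5/2}\lesssim\theta^6\delta^{3/4}e_H$ and $\Lambda\rho^3\lesssim\theta^7\delta^{3/2}$. For small $\delta$ we conclude that
\begin{equation}\label{small}
\rho\le\tfrac1{10},\qquad\Lambda\rho^{\frac52}\le e_H,\qquad\Lambda\rho^3\le\delta.
\end{equation}
Lemma \ref{l4} and Corollary \ref{k1} now give, for $t_0\in J$ and all $N$ with $\min(N,L)=H$,
\begin{equation}\label{step}
\n{u_{\le H}}{W_H(J)}\lesssim\n{u_{\le H}(t_0)}{L^2}+\mu_H,\qquad\n{u_N}{V(J)}\lesssim\n{u_N(t_0)}{L^2}+\mu_N.
\end{equation}
First take $H=L$, $J=[0,T]$ and $t_0=0$. By (\ref{data}) we get the required bounds for $u_{\le L}$ and for $u_N$, $N\ge L$. In particular $\n{u_{\le L}(t)}{L^2}\lesssim\mu_L$ on all of $[0,T]$. For $H<L$ this controls $u_{\le H}(t_0)$ and $u_H(t_0)$ at every $t_0\in[0,T]$, and $\mu_H=\mu_L$. So (\ref{step}) gives the remaining bounds, and (\ref{boot}) is proved.

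To remove the assumption in (\ref{boot}), choose $\tau>0$ with $\tau\sup_{[0,T_L]}\n{(u^4)_x}{L^2}\le\delta$. Let $J=[T,T']\subset[0,T_L]$ with $|J|\le\tau$. Duhamel's formula, Minkowski's inequality and the bilinear estimate for free solutions show that
\[\n{u_N}{V(J)}\lesssim\n{u_N(T)}{L^2}+\delta,\qquad\n{u_{\le H}}{W_H(J)}\lesssim\n{u_{\le H}(T)}{L^2}+\delta.\]
By subadditivity $X(T')\lesssim X(T)+1$. Also $X(0)\lesssim1$ by (\ref{data}). If $\theta$ exceeds an absolute constant, finitely many applications of (\ref{boot}) lead to $X(T_L)\le C_2$.

It remains to estimate the $H^s$-norm. Let $H=L$, $J=[0,T_L]$ and $y_N=\n{u_N}{V(J)}$. For $N>L$ we have $N/16>K$, so by Corollary \ref{k1} and (\ref{small})
\[y_N\lesssim\n{u_N(0)}{L^2}+\delta\sum_{M\ge N/16}(N/M)^{\frac56}y_M.\]
For the four values $L/8\le M\le L$ we use $y_M\le\rho M^{1/6}\le L^{1/6}$. The sum $Z^2=\sum_{N>L}(N/L)^{2s}y_N^2$ is finite, since $u$ is smooth. As $\frac56+s>0$, Young's inequality and (\ref{equiv}) give
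\[Z\lesssim_sL^{\frac16}\n{U(0)}{H^s}+\delta L^{\frac16}+\delta Z.\]
For $\delta\le\delta_s$ the last term is absorbed. Together with $\n{u_{\le L}(t)}{L^2}\le C_2\delta L^{1/6}$, $\delta\le\n{U(0)}{H^s}$ and (\ref{equiv}), this proves $\n{U(t)}{H^s}\lesssim_s\n{U(0)}{H^s}$ for $0\le t\le L^3T_L$.
\eop

Recall the local result of \cite{G}. For $s>-\frac16$ and $u_0\in H^s$ there is a unique solution in the time restricted Bourgain space $X_{s,b}\subset C_tH^s_x$, for suitable $b>\frac12$. Its lifespan is bounded below in terms of $\n{u_0}{H^s}$, and it depends continuously on the data.

\begin{satz}\label{t2}
For every $s>-\frac16$ the Cauchy problem for gKdV-3 is globally wellposed for real valued data in $H^s(\R)$. There are constants $A_s$ and $C(s,B)$ such that, if $\n{u_0}{H^s}\le B$,
\[\n{u(t)}{H^s}\le C(s,B)\exp\Big(A_s\sqrt{\log(2+|t|)}\Big)\n{u_0}{H^s}\qquad\mbox{for all }t\in\R.\]
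\end{satz}

Proof: Let $u\ne0$ be smooth. For $\lambda\ge1$ consider the solution $u^\lambda(t,x)=\lambda^{-2/3}u(\lambda^{-3}t,\lambda^{-1}x)$. We have $\n{u^\lambda(\lambda^3t)}{H^s}=\lambda^{-1/6}\n{\langle\xi/\lambda\rangle^s\hat u(t)}{L^2}$, and in particular
\begin{equation}\label{delta}
\delta(\lambda):=\n{u^\lambda(0)}{H^{-1/6}}=\n{(\lambda^2+\xi^2)^{-\frac1{12}}\hat u_0}{L^2}.
\end{equation}
With $\sigma=\min(s,0)+\frac16>0$ this gives $\delta(\lambda)\le B\lambda^{-\sigma}$. Choose $\lambda_0=\lambda_0(s,B)$ so large that for $\lambda\ge\lambda_0$
\[\delta(\lambda)\le\lambda^{-\sigma/2}\le\delta_s,\qquad\lambda^{-3}\exp\big(\tfrac14\gamma\sigma^2\log^2\lambda\big)\ge\exp\big(\tfrac18\gamma\sigma^2\log^2\lambda\big).\]
We apply Theorem \ref{t1} to $u^\lambda$ and use $1\le\langle\xi\rangle/\langle\xi/\lambda\rangle\le\lambda$ to get
\[\n{u(t)}{H^s}\le C_s\lambda^{|s|}\n{u_0}{H^s}\qquad\mbox{for }|t|\le\exp\big(\tfrac18\gamma\sigma^2\log^2\lambda\big).\]
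The choice $\log\lambda=\log\lambda_0+\sigma^{-1}\sqrt{8\gamma^{-1}\log(2+|t|)}$ gives the asserted bound for smooth solutions. For general $u_0$ we approximate by $P_{\le N}u_0$. By continuous dependence the bound holds on every compact subinterval of the maximal interval of existence. Since the local lifespan depends only on the norm, that interval is $\R$. Uniqueness and continuous dependence follow by iterating the local result.
\eop

\begin{kor}\label{k2}
Let $A=2\gamma^{-1/2}$, let $u_0\in H^{-1/6}(\R)$ be real valued, and define $\delta(\lambda)$ by the right hand side of (\ref{delta}). Assume that
\begin{equation}\label{cond}
\liminf_{\lambda\to\infty}e^{A\sqrt{\log\lambda}}\,\delta(\lambda)<\infty.
\end{equation}
Then there is a global distributional solution $u\in C(\R,H^{-1/6})\cap L^4_{t,loc}L^\infty_x$ with $u(0)=u_0$. Whenever smooth real data tend to $u_0$ in $H^{-1/6}$, their solutions tend to $u$ in $C([-T,T],H^{-1/6})$ for every $T$. Condition (\ref{cond}) holds in particular if $e^{A\sqrt{\log\langle\xi\rangle}}\langle\xi\rangle^{-1/6}\hat u_0\in L^2$.
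\end{kor}

Proof: For $|J|\le1$ put $Y(f)=(\sum_NN^{-1/3}\n{f_N}{V(J)}^2)^{1/2}$. This norm controls that of $L^\infty_tH^{-1/6}_x$ and, by Lemma \ref{l2}, ii) and Bernstein's inequality, that of $L^4_tL^\infty_x$. For smooth solutions $v,\tilde v$, Corollary \ref{k1} with $K=1$ and Young's inequality give
\begin{eqnarray*}
Y(v)&\lesssim&\n{v(t_0)}{H^{-1/6}}+Y(v)^4,\\
Y(v-\tilde v)&\lesssim&\n{(v-\tilde v)(t_0)}{H^{-1/6}}+(Y(v)+Y(\tilde v))^3\,Y(v-\tilde v).
\end{eqnarray*}
For smooth $v$ the quantity $Y(v)$ depends continuously on the endpoints of $J$. Hence, if $v(t_0)$ and $\tilde v(t_0)$ are small enough in $H^{-1/6}$, then $Y(v)$ and $Y(\tilde v)$ are small and
\begin{equation}\label{lip}
Y(v-\tilde v)\lesssim\n{(v-\tilde v)(t_0)}{H^{-1/6}}.
\end{equation}
Let $u_0\ne0$ and $T>0$. Since $\gamma A^2=4>3$, condition (\ref{cond}) provides a $\lambda$ for which $\delta(\lambda)$ is as small as we wish and $\exp(\gamma\log^2(2\delta(\lambda)))\ge\lambda^3T$. Take smooth real data tending to $u_0$ and rescale them by this $\lambda$. Their $H^{-1/6}$-norms are eventually at most $2\delta(\lambda)$. By Theorem \ref{t1} the rescaled solutions remain $O(\delta(\lambda))$ in $H^{-1/6}$ for $|t|\le\lambda^3T$. Applying (\ref{lip}) on finitely many consecutive intervals, we see that they form a Cauchy sequence in $C_tH^{-1/6}_x\cap L^4_tL^\infty_x$ there. The limit solves the equation and does not depend on the approximating sequence. The last assertion follows from
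\[e^{A\sqrt{\log\lambda}}(\lambda^2+\xi^2)^{-\frac1{12}}\lesssim e^{A\sqrt{\log\langle\xi\rangle}}\langle\xi\rangle^{-\frac16},\qquad\lambda\ge1.\]
This is obvious for $\langle\xi\rangle\ge\lambda$, and otherwise one uses $\sqrt{\log\lambda}\le\sqrt{\log\langle\xi\rangle}+\sqrt{\log(\lambda/\langle\xi\rangle)}$.
\eop

\emph{Remark}: For every $u_0\in H^{-1/6}$ we have $\delta(\lambda)\to0$, but the convergence can be arbitrarily slow. The time in (\ref{main}) is then too short to compensate for the factor $\lambda^3$ lost in rescaling. This is why our argument does not reach arbitrary data at the endpoint.

\end{document}
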